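\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ad}{Ad}

\title{Global Rigidity of Conjugacy for Zariski Dense Actions\\ on Tori and Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For strongly irreducible groups of affine maps of a torus, and for Zariski dense subgroups of a noncompact simple Lie group acting on a compact quotient by a lattice, we prove that every topological conjugacy to a smooth action is a smooth diffeomorphism. The smooth action is not assumed to be close to the algebraic one or to have any hyperbolicity, and the group may be free.
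\end{abstract}

\section{Introduction}

A hyperbolic automorphism of a torus is topologically conjugate to each of its $C^1$-small perturbations. The conjugacy is rarely differentiable, since a perturbation can change the eigenvalues at a periodic orbit. To be automatically smooth, a conjugacy must respect more structure than one diffeomorphism provides.

One source of such structure is higher rank. On tori and nilmanifolds, actions with an Anosov element have been smoothly classified for abelian groups without rank-one factors \cite{RW1} and, under a lifting hypothesis, for higher-rank lattices \cite{BRW}. For higher-rank results without an Anosov element, see \cite{KRH} and the recent work \cite{RW2} on real-analytic actions.

A second source is non-invertibility. An, Gan, Gu and Shi \cite{AGGS} on tori, and Gu and Li \cite{GL} on nilmanifolds, studied Anosov maps with one-dimensional stable bundle. They showed that, under an algebraic non-invertibility condition, a conjugacy to the linear part is smooth along stable leaves.

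Neither source is available for a free group of diffeomorphisms. On the two-torus, Cawley \cite{Ca} obtained a regularity theorem in the Anosov setting. The closest result to ours is due to Gorodnik, Hitchman and Spatzier \cite{GHS}. It covers Zariski dense subgroups of $SL(d,\Z)$ acting on $\T^d$, and Zariski dense subgroups of a noncompact simple Lie group acting on a compact quotient. It says that a topological conjugacy to a smooth action is smooth, \emph{provided that the smooth action is $C^1$-close to the algebraic one}. More recently, Brown and Shi \cite{BS} obtained simultaneous smooth linearization for certain perturbations of Anosov automorphisms from an equality of Lyapunov exponents.

\subsection{Rigidity of conjugacy}

The theorem of \cite{GHS} leaves the following global problem open.

\medskip
\noindent\textbf{Question.} \textit{Suppose that an arbitrary smooth action is topologically conjugate to the algebraic action of a Zariski dense group. Must the conjugacy be smooth?}
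\medskip

We answer it affirmatively. A linear group is \emph{strongly irreducible} if it preserves no finite union of proper nonzero real subspaces. We call an action of a group $\Gamma$ on a space $X$ \emph{standard} in the following two cases.
\begin{itemize}
\item[(T)] $X=\T^d$ with $d\ge2$, and $\Gamma<GL(d,\Z)\ltimes\T^d$ is a group of affine maps whose linear parts are strongly irreducible on $V=\R^d$.
\item[(S)] $X=G/\Lambda$, where $G$ is a connected noncompact simple Lie group with finite center and $\Lambda$ is a cocompact lattice. The group $\Gamma<G$ acts by left translations, and $\Ad\Gamma$ is Zariski dense in $\Ad G$. Here $V$ is the real Lie algebra of $G$, and the linear part of $\gamma$ is $\Ad\gamma$.
\end{itemize}
In both cases $m$ denotes the Haar probability measure on $X$.

Our main tool is modelled on the density of preimages in \cite{AGGS,GL}. In those papers, two stable segments with the same $n$-th image are compared, and density of preimages allows the second segment to be placed near any given point. On the universal cover, the two segments are related by $F^{-n}\circ T\circ F^n$, where $F$ lifts the map and $T$ is a deck transformation. Our maps are invertible, so we replace $T$ by a second element of the group. Given $A,b\in\Gamma$, we regard
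\[
x'=B_nx,\qquad B_n:=A^{-n}bA^n,
\]
as a \emph{twisted preimage} of $A^nx$: the $n$-th images of $x$ and $x'$ agree up to the fixed map $b$. Twisted preimages become dense in the following sense.

\begin{theorem}\label{intro: density}
For every standard action there are $A,b\in\Gamma$ with the following properties.
\begin{enumerate}
\item The linear part of $A$ is diagonalizable over $\mathbb C$, and the smallest modulus $e^{-\chi}$ of its eigenvalues is less than $1$.
\item Let $E\subset V$ be the real spectral subspace of $A$ for the modulus $e^{-\chi}$, and $P:V\to E$ the spectral projection. Then $a:=Pb|_E$ is invertible.
\item $m(Y\cap B_n^{-1}Y')\to m(Y)m(Y')$ for all measurable $Y,Y'\subset X$.
\end{enumerate}
\end{theorem}

With this tool we prove the main result.

\begin{theorem}\label{intro: main}
Consider a standard action of $\Gamma$ on $X$. Let $\rho$ be an action of $\Gamma$ by $C^r$ diffeomorphisms of a closed manifold $M$, where $r\in\{2,3,\dots,\infty\}$. Let $h:M\to X$ be a homeomorphism such that $h\circ\rho(\gamma)=\gamma\circ h$ for all $\gamma\in\Gamma$.

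If $r=\infty$, then $h$ is a $C^\infty$ diffeomorphism. If $r<\infty$, then $h$ is a $C^{r-1+\alpha}$ diffeomorphism for every $\alpha\in(0,1)$.
\end{theorem}

\begin{remark}
The action $\rho$ is not assumed to have a dominated splitting or an invariant volume, and $h$ is not assumed to be H\"older continuous. Some hypothesis on the linear parts is needed: the conclusion fails for the cyclic group generated by a hyperbolic automorphism. We do not treat reducible linear parts or actions of class $C^1$.
\end{remark}

\begin{remark}
The use of the sequences $A^{-n}bA^n$ along fast stable manifolds, including their use to match these manifolds with the algebraic ones, comes from \cite{GHS}. Affine parameters on Pesin manifolds come from \cite{KK,KS}. Two steps replace the closeness assumption. First, density of twisted preimages is used, in the manner of \cite{GL}, to compare the affine parameters at two arbitrary typical points. Second, equidistribution of random walks turns the resulting almost everywhere information into a bound on the Lyapunov exponents of \emph{all} invariant measures.
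\end{remark}

\subsection{Rigidity of the invariant smooth structure}

Applying Theorem \ref{intro: main} to the identity map, we find that the group determines the smooth structure.

\begin{corollary}\label{intro: structure}
For a standard action, the usual smooth structure is the only one on the topological manifold $X$ for which $\Gamma$ acts by $C^\infty$ diffeomorphisms.
\end{corollary}

On tori, we get a criterion for simultaneous linearization.

\begin{corollary}\label{intro: equivalence}
Let $f_1,\dots,f_k$ be $C^\infty$ diffeomorphisms of $\T^d$, $d\ge2$, whose linear parts generate a strongly irreducible group. The following are equivalent:
\begin{enumerate}
\item one homeomorphism conjugates all the $f_i$ to affine maps;
\item one $C^\infty$ diffeomorphism conjugates all the $f_i$ to affine maps.
\end{enumerate}
When they hold, the $f_i$ preserve a common smooth volume. Moreover, each element of $\langle f_1,\dots,f_k\rangle$ then has the Lyapunov exponents of its linear part at every point, and is Anosov if its linear part is hyperbolic.
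\end{corollary}

\begin{remark}
A subgroup of $GL(2,\Z)$ is strongly irreducible as soon as it is not virtually cyclic. An example is the free group of infinite index generated by $\left(\begin{smallmatrix}1&3\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\3&1\end{smallmatrix}\right)$. Case (T) also includes all Zariski dense subgroups of $SL(d,\Z)$ and of $Sp(2n,\Z)$. It includes the integer points of $SO(2,1)$ acting on $\T^3$, although no element of this group is Anosov or even ergodic.
\end{remark}

The paper is arranged as follows.

Section \ref{sec: prelim} states the results on random walks that we quote, and constructs affine parameters on fast stable manifolds.

Section \ref{sec: density} contains the proof of Theorem \ref{intro: density}.

In Section \ref{sec: rigidity}, we first show that $h^{-1}$ is differentiable in measure (Theorem \ref{thm: L}). We then bound the Lyapunov exponents of all invariant measures of $\rho(A)$ (Theorem \ref{thm: exponents}). Finally we bootstrap the regularity, and deduce Theorem \ref{intro: main} and Corollary \ref{intro: equivalence}.

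\section{Preliminaries}\label{sec: prelim}

We begin with notation that covers both cases. Let $d=\dim V$. For $x\in X$ and $w\in V$, the expression $x+w$ has its usual meaning in case (T), and means $\exp(w)x$ in case (S). We write $\gamma w$ for the image of $w$ under the linear part of $\gamma$, so that
\[
\gamma(x+w)=\gamma x+\gamma w .
\]
The translations $x\mapsto x+w$ preserve $m$. By Lusin's theorem, any measurable map $\psi$ from $X$ to a separable metric space satisfies
\begin{equation}\label{eq: Lusin}
\psi(\,\cdot+w)\to\psi\quad\text{in measure as }w\to0 .
\end{equation}
By compactness there is $r_0>0$ such that the maps $w\mapsto x+w$ are uniformly bi-Lipschitz embeddings of the ball $|w|\le r_0$. A convenient norm on $V$ is chosen at the end of Section \ref{sec: density}.

Let $\rho$ and $h$ be as in Theorem \ref{intro: main}, and put $g=h^{-1}$. We embed $M$ smoothly in some $\R^N$, give it the induced Riemannian metric, and set
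\[
\delta(x,w)=|g(x+w)-g(x)| .
\]
Since $g$ is a homeomorphism of compact spaces,
\begin{equation}\label{eq: delta}
\lim_{w\to0}\ \sup_{x}\delta(x,w)=0,\qquad \inf_{x}\ \inf_{c\le|w|\le r_0}\delta(x,w)>0\quad\text{for }0<c\le r_0 .
\end{equation}
Let $\Pi_y:\R^N\to T_yM$ be the orthogonal projection. For a $C^2$ diffeomorphism $f$ and $y,y'\in M$, Taylor's formula gives
\begin{equation}\label{eq: Taylor}
\begin{aligned}
\Pi_y(y'-y)&=y'-y+O(|y'-y|^2),\\
\Pi_{fy}(fy'-fy)&=D_yf\,\Pi_y(y'-y)+O(|y'-y|^2).
\end{aligned}
\end{equation}
The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Standard actions and random walks}

To prove Theorems \ref{intro: density} and \ref{intro: main}, we may replace $\Gamma$ by any subgroup whose action is still standard. Let $\mathbf H$ be the Zariski closure of the group of linear parts. After passing to a subgroup of finite index, $\mathbf H$ is Zariski connected. It acts irreducibly on $V$, and it is semisimple; for case (T), see \cite[\S8]{BQ1}. In characteristic zero, a Zariski dense subgroup of a connected semisimple group contains a finitely generated Zariski dense subgroup \cite{Ti}. So from now on we assume:
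\begin{quote}
\emph{$\Gamma$ is finitely generated, and $\mathbf H$ is Zariski connected, semisimple and irreducible on $V$.}
\end{quote}
In particular the linear parts have determinant $1$, and every subgroup of finite index is irreducible on $V$. Also, finitely many nonempty Zariski open conditions on $\mathbf H$ can always be met by a single element of $\Gamma$.

Let $\nu$ be the uniform measure on a finite symmetric generating set of $\Gamma$. Let $\gamma_n=s_n\cdots s_1$, where the $s_i$ are independent with law $\nu$. We use the following known results.

\begin{theorem}\label{thm: walk}
The following statements hold.
\begin{enumerate}
\item If $\Gamma x$ is infinite, the average of the laws of $\gamma_0x,\dots,\gamma_{n-1}x$ converges weakly to $m$.
\item Every proper closed $\Gamma$-invariant subset of $X$ is finite.
\item There is $\lambda>0$ such that $\frac1n\log\|\gamma_n\|\to\lambda$ almost surely, and $\frac1n\log|\gamma_nw|\to\lambda$ in probability, uniformly over unit vectors $w\in V$.
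\end{enumerate}
\end{theorem}

In case (S), items 1 and 2 are due to Benoist and Quint \cite{BQ1,BQ2}. In case (T), item 1 is \cite[Theorem 1.1]{HS} for linear actions, extending \cite{BFLM}, and is proved in \cite{HLL} for affine actions. Item 2 for linear actions is in \cite{BQ1}. The affine case of item 2 reduces to the linear one. Indeed, by item 1 a nonempty proper closed invariant set contains a point with finite orbit, and the stabilizer of this point acts linearly once the point is taken as origin. Item 3 is Furstenberg's theorem for unbounded strongly irreducible subgroups of $SL(V)$; see \cite[Chapter 4]{BQ3}.

\begin{remark}\label{rmk: countable}
Only countably many points have a finite $\Gamma$-orbit. Indeed, a finite orbit avoids some member of a countable base of nonempty open sets. By item 2, only finitely many points have an orbit avoiding a given member.
\end{remark}

\subsection{Fast stable manifolds}

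In this subsection $f$ is any $C^2$ diffeomorphism of $M$. We call $y\in M$ \emph{regular} if it is Lyapunov--Perron regular and its smallest Lyapunov exponent $-\tau=-\tau(y)$ is negative. Let $F_y$ be the corresponding Oseledets space, and let $Q=Q_y$ be the projection onto $F_y$ along the other Oseledets spaces.

Let $\eps\in(0,1)$ be such that $20\eps$ is at most $\tau$, and at most the gap between $-\tau$ and the next exponent, if there is one. The construction of Lyapunov norms \cite{BP} gives norms $\|\cdot\|_j$ on $T_{f^jy}M$, $j\in\Z$, and a constant $C_1$ depending measurably on $y$, with the following properties.
\begin{itemize}
\item[(L1)] $|z|\le\|z\|_j\le C_1e^{\eps|j|}|z|$, and $\|z\|_j=\|Qz\|_j+\|z-Qz\|_j$.
\item[(L2)] $Df^{-1}$ multiplies the norm of a vector in $F$ by a factor in $[e^{\tau-\eps},e^{\tau+\eps}]$, and the norm of a vector in $\ker Q$ by at most $e^{\tau-5\eps}$.
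\item[(L3)] The map $\hat f_j=\Exp^{-1}_{f^{j-1}y}\circ f^{-1}\circ\Exp_{f^jy}$ is defined for $\|\zeta\|_j\le1/C_1$, and there $\|D_\zeta\hat f_j-Df^{-1}\|\le C_1e^{\eps|j|}\|\zeta\|_j$ in the Lyapunov norms.
\end{itemize}
Here $\Exp$ is the Riemannian exponential map, and (L3) follows from (L1) after enlarging $C_1$. In particular, $\hat f_j$ is $e^{\tau+2\eps}$-Lipschitz on the ball
\[
\mathcal B_j=\{\|\zeta\|_j\le\eps C_1^{-1}e^{-\eps|j|}\}.
\]

\begin{lemma}\label{lem: Lipschitz}
If $y$ is regular and $t>\tau(y)$, there is $\ell$ such that
\begin{equation}\label{eq: Lipschitz}
|f^{-k}y'-f^{-k}y|\le\ell e^{tk}|y'-y|\quad\text{for all }y'\in M,\ k\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Take $3\eps<t-\tau$, and write $y'=\Exp_y\zeta$ with $|\zeta|$ minimal. If $e^{(\tau+3\eps)k}\|\zeta\|_0\le\eps/C_1$, the first $k$ backward images of $\zeta$ lie in the balls $\mathcal B_j$, and the last one has norm at most $e^{(\tau+2\eps)k}\|\zeta\|_0$. Otherwise $e^{tk}|y'-y|$ is bounded below, and \eqref{eq: Lipschitz} holds because $M$ is bounded.
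\end{proof}

\begin{definition}
A \emph{block} is a compact set $K$ of regular points on which $\tau$ is constant, $Q_y$ is continuous, and (L1)--(L3) hold with common constants $\eps$ and $C_1$.
\end{definition}

A single regular point is a block. If $\tau$ is almost everywhere equal to a positive constant for an invariant probability measure, then Lusin's theorem gives blocks of measure arbitrarily close to $1$, with $\eps$ arbitrarily small.

The next proposition is a form of the non-stationary linearization in \cite{KK,KS}. We include a proof because we need the convergence statement in item 3.

\begin{proposition}\label{prop: Phi}
For each regular $y$ and each $u\in F_y$, there is a unique point $\Phi_y(u)\in M$ such that
\begin{equation}\label{eq: Phi}
f^j\Phi_y(u)=f^jy+D_yf^ju+O(e^{-3\tau j/2}),\qquad j\ge0 .
\end{equation}
These points have the following properties.
\begin{enumerate}
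\item $\Phi_y$ is injective, and $\Phi_y(u)=y+u+O(|u|^2)$ as $u\to0$.
\item For $y$ in a block and $u$ bounded, the constant in \eqref{eq: Phi} is uniform, and $\Phi_y(u)$ is continuous in $(y,u)$.
\item Let $n\to\infty$ along a sequence of integers, and let $y_n\to y$ in a block $K$. Suppose that $z_n\in T_{f^ny_n}M$ satisfy
\[
|z_n|=O(e^{-(\tau-\eps)n}),\qquad u_n:=(D_{y_n}f^n)^{-1}Qz_n\to u .
\]
Then $f^{-n}(\Exp z_n)\to\Phi_y(u)$.
\item If $y'=\Phi_y(u_0)$ is regular and $\tau(y')=\tau(y)$, there is an injective linear map $J:F_y\to F_{y'}$ with $\Phi_y(u_0+u)=\Phi_{y'}(Ju)$ for all $u\in F_y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that two points satisfy \eqref{eq: Phi}. For large $j$, their $j$-th images have chart coordinates in $\mathcal B_j$, at distance $O(e^{(\eps-3\tau/2)j})$. Pull them back to a fixed large time by the $e^{\tau+2\eps}$-Lipschitz maps $\hat f_i$, and let $j\to\infty$. This shows that the points coincide.

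Now consider the situation of item 3, and fix any $\kappa>2C_1|u|$.

\begin{claim*}
There are $C_2,C_3$, depending only on $K$ and its constants, with the following property. Let $j_0\ge0$ be the least integer with $C_2\kappa e^{-\tau j_0/2}\le1/4$. Then every limit point $z$ of $f^{-n}(\Exp z_n)$ satisfies
\begin{equation}\label{eq: Phi uniform}
|f^jz-f^jy-D_yf^ju|\le C_3\kappa^2e^{-3\tau j/2}\quad\text{for }j\ge j_0 .
\end{equation}
\end{claim*}

\begin{proof}[Proof of Claim]
Fix a large $n$ and use the charts along the orbit of $y_n$. Put $\beta=\tau-3\eps$, $\zeta_n=z_n$ and $\zeta_{j-1}=\hat f_j\zeta_j$. We show by downward induction that $\|\zeta_j\|_j\le\kappa e^{-\beta j}$ for $j_0\le j\le n$. Assume this for the indices in $(j,n]$. We have
\[
\zeta_j-Df^ju_n=Df^{j-n}(z_n-Qz_n)+\sum_{i=j+1}^nDf^{j-i+1}\bigl(\hat f_i\zeta_i-Df^{-1}\zeta_i\bigr).
\]
By (L1)--(L3), and since $2\beta-\eps\ge3\tau/2$,
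\begin{align*}
\|\zeta_j-Df^ju_n\|_j
&\le Ce^{(\tau-5\eps)(n-j)}e^{-(\tau-2\eps)n}+\sum_{i>j}e^{(\tau+\eps)(i-j)}C_1\kappa^2e^{-(2\beta-\eps)i}\\
&\le Ce^{-\eps n}e^{-\beta j}+C_2\kappa^2e^{-3\tau j/2}.
\end{align*}
We take $C_2\ge C_1$, so that the inductive bound keeps $\zeta_i$ in the domain of $\hat f_i$. For $n$ large and $j\ge j_0$, each of the last two terms is at most $\frac14\kappa e^{-\beta j}$. Also $\|Df^ju_n\|_j\le\frac12\kappa e^{-\beta j}$. This completes the induction. Now fix $j$, use $\Exp_{p}\zeta=p+\zeta+O(|\zeta|^2)$, and let $n\to\infty$ in the last estimate. This gives \eqref{eq: Phi uniform}.
\end{proof}

Taking $y_n=y$ and $z_n=D_yf^nu$ proves that $\Phi_y(u)$ exists, with a uniform constant in \eqref{eq: Phi}. The claim and uniqueness give item 3. The uniform estimate passes to limits in $(y,u)$, so uniqueness also gives the continuity in item 2. For small $u\neq0$ we can take $\kappa=3C_1|u|$ and $j_0=0$, which gives the expansion in item 1. If $\Phi_y(u)=\Phi_y(u')$, then $D_yf^j(u-u')=O(e^{-3\tau j/2})$, so $u=u'$.

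For item 4, let $z=\Phi_y(u_0+u)$ and $\zeta_j=\Pi_{f^jy'}(f^jz-f^jy')$. By \eqref{eq: Phi},
\begin{equation}\label{eq: difference}
f^jz-f^jy'=D_yf^ju+O(e^{-3\tau j/2}).
\end{equation}
By \eqref{eq: Taylor}, $|\zeta_{j+1}-Df\zeta_j|\le e^{-2\tau j+o(j)}$. Summing these errors with (L1) and (L2) at $y'$, we see that $u'=\lim_j(D_{y'}f^j)^{-1}\zeta_j$ exists, and that $D_{y'}f^ju'=\zeta_j+O(e^{-3\tau j/2})$. Hence $u'\in F_{y'}$ and $z=\Phi_{y'}(u')$. By \eqref{eq: difference},
\[
u'=\lim_j(D_{y'}f^j)^{-1}\Pi_{f^jy'}D_yf^ju,
\]
which is linear in $u$. This linear map is injective because $\Phi_y$ is.
\end{proof}

\section{Density of twisted preimages}\label{sec: density}

In this section we prove Theorem \ref{intro: density}. The torus case needs a lemma, in which we work with the complex points of $\mathbf H$ acting on row vectors.

\begin{lemma}\label{lem: weights}
In case (T), let $\mathbf T$ be a maximal torus of $\mathbf H$, and let $W$ be one of its weight spaces. Then $W\cap Wb=0$ for all $b$ in a nonempty Zariski open subset of $\mathbf H$.
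\end{lemma}

\begin{proof}
The condition is open, so it suffices to find one such $b$. If the weight is nonzero, some element of the Weyl group moves it, because $\mathbf H$ is semisimple. A representative of this element will do.

If the weight is zero, then $W\cap Wb$ is fixed pointwise by $\mathbf T$ and by $b^{-1}\mathbf Tb$. These two tori generate a closed connected subgroup. There are only finitely many proper closed connected subgroups $\mathbf H'\supset\mathbf T$, since each is determined by a set of roots. For each of them, the set of $b$ with $b^{-1}\mathbf Tb\subset\mathbf H'$ is closed. It is proper, because the conjugates of $\mathbf T$ have dense union. So for some $b$ the two tori generate $\mathbf H$, which fixes no nonzero vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro: density}]
Once $A$ is chosen, item 2 is a Zariski open condition on $b$, and the identity satisfies it. So it suffices to find $A$ as in item 1 for which item 3 follows from a nonempty Zariski open condition on $b$.

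\emph{Case (S).} A Zariski dense subgroup of $G$ contains an $\R$-regular element $A$ \cite{Pr}. Such an element is semisimple, and since $G$ is noncompact it satisfies item 1. Let $E^+$ be the spectral subspace for the largest modulus. By irreducibility, $Pb|_{E^+}\ne0$ is a nonempty open condition. It implies $\|\Ad B_n\|\to\infty$. By the Howe--Moore theorem \cite{HM}, the matrix coefficients of $G$ on the functions of mean zero in $L^2(X)$ vanish at infinity. This gives item 3.

\emph{Case (T).} A ratio of two eigenvalues of a matrix in $SL(d,\Z)$ has degree at most $d^2$ over $\mathbb Q$. So there is $q=q(d)$ such that, if this ratio is a root of unity, its order divides $q$. Let $k\ge2$ be the number of distinct weights of a maximal torus of $\mathbf H$. Choose $A\in\Gamma$ whose linear part is regular semisimple in $\mathbf H$ and has a $q$-th power with $k$ distinct eigenvalues. These are nonempty open conditions.

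Let $\alpha_1,\dots,\alpha_k$ be the distinct eigenvalues of $A$, and $W_1,\dots,W_k$ its eigenspaces of row vectors. The $W_i$ are the weight spaces of a maximal torus, and no ratio $\alpha_i/\alpha_j$ with $i\ne j$ is a root of unity. By Kronecker's theorem the $\alpha_i$ cannot all have modulus $1$. Since the determinant is $1$, item 1 follows.

By Lemma \ref{lem: weights}, we may require $W_i\cap W_ib=0$ for all $i$. By Fourier expansion, item 3 follows if for all integer row vectors $\xi\ne0$ and $\xi'$ we have $\xi B_n\ne\xi'$ for large $n$. Suppose instead that $\xi A^{-n}b=\xi'A^{-n}$ for infinitely many $n$. Taking components $\xi_i,\xi_i'\in W_i$, we get
\[
\sum_{i=1}^k\alpha_i^{-n}(\xi_ib-\xi_i')=0\quad\text{for infinitely many }n .
\]
By the Skolem--Mahler--Lech theorem \cite{EPSW}, an exponential sum in which no ratio of two bases is a root of unity has finitely many zeros, unless all its coefficients vanish. So $\xi_ib=\xi_i'\in W_i\cap W_ib=0$ for every $i$. Hence $\xi=0$, a contradiction.
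\end{proof}

We fix $A$ and $b$ for the rest of the paper. Choose an inner product on $V$ for which the spectral subspaces of $A$ with different moduli are orthogonal, and $A$ is a similarity on each of them. Then $A=\Theta A_+$ on $V$, where $\Theta$ is orthogonal, $A_+$ is a positive scalar on each of these subspaces, and the two maps commute. Let $e^{\chi^+}>1$ be the largest modulus, $E^+$ its subspace, and $P^+$ the projection onto $E^+$.

For $n\ge0$ we have $\|A^{-n}\|=e^{\chi n}$, and $|A^ns|=e^{-\chi n}|s|$ for $s\in E$. Choose an infinite set $\mathcal N$ of positive integers along which $\Theta^n\to I$. Since $e^{-\chi n}A_+^{-n}\to P$,
\begin{equation}\label{eq: Bn}
B_n|_E\to a\quad\text{as }n\to\infty\text{ in }\mathcal N .
\end{equation}
In case (S), $[E,E]=0$, because $A$ has no eigenvalue of modulus $e^{-2\chi}$. So in both cases $(x+s)+s'=x+(s+s')$ for $s,s'\in E$.

\section{Rigidity of conjugacy and Lyapunov exponents}\label{sec: rigidity}

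In this section $f=\rho(A)$, so that $f\circ g=g\circ A$. We write $\tau(x)$, $F_x$ and $\Phi_x$ for the objects attached to $f$ at $g(x)$, and we use $g$ to speak of regular points and blocks in $X$.

Almost every point of $X$ is regular. Otherwise, $f^{-1}$ would have no positive exponent on the image of some $A$-invariant set of positive measure. The normalized restriction of $m$ to this set would have zero entropy, by Ruelle's inequality for $f^{-1}$. But its entropy is positive, by Pesin's formula for $A^{-1}$ \cite{BP}.

\subsection{Conjugacy implies differentiability in measure}

The aim of this subsection is to deduce the following from the density of twisted preimages.

\begin{theorem}\label{thm: L}
There is a measurable family of linear isomorphisms $L(x):V\to T_{g(x)}M$, defined almost everywhere, such that
\begin{equation}\label{eq: in measure}
|w|^{-1}\bigl(g(x+w)-g(x)-L(x)w\bigr)\to0\quad\text{in measure as }w\to0,
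\end{equation}
and, for every $\gamma\in\Gamma$ and almost every $x$,
\begin{equation}\label{eq: cocycle}
D_{g(x)}\rho(\gamma)\,L(x)=L(\gamma x)\,\gamma .
\end{equation}
\end{theorem}

Let $V^s$ be the stable subspace of $A$. The map $w\mapsto x+w$ is injective on $V^s$, as one sees by applying a high power of $A$. Let $x$ be regular and $u\in F_x$. By \eqref{eq: Phi}, for large $j$ we have $A^jh(\Phi_x(u))=A^jx+w_j$ with $w_j\to0$, and then $w_{j+1}=Aw_j$. So there is a unique $\phi_x(u)\in V^s$ with
\[
\Phi_x(u)=g(x+\phi_x(u)).
\]
The map $\phi_x:F_x\to V^s$ is the conjugacy written in the affine parameter. It is injective, and $\phi_x(0)=0$. By Proposition \ref{prop: Phi}(2), $\phi_x(u)$ is continuous in $(x,u)$ for $x$ in a block.

\begin{lemma}\label{lem: fast}
The function $\tau$ is constant almost everywhere, and $\phi_x(F_x)\subset E$ for almost every $x$.
\end{lemma}

\begin{proof}
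For $t>0$, let $Y(t,\ell)$ be the set of $x$ such that $y=g(x)$ satisfies \eqref{eq: Lipschitz}. For nonzero $w\in V^s$, define $\chi(w)\in(0,\chi]$ by $|A^nw|\asymp e^{-\chi(w)n}$. This number takes finitely many values, and it equals $\chi$ exactly when $w\in E$.

\begin{claim*}
Let $x$ be regular, $w\in\phi_x(F_x)\setminus\{0\}$, $\gamma\in\Gamma$ and $c>0$. Suppose that, for infinitely many $n>0$, we have $\gamma A^nx\in Y(t,\ell)$ and $|P\gamma A^nw|\ge c|A^nw|$. Then $t\,\chi(w)\ge\tau(x)\,\chi$.
\end{claim*}

\begin{proof}[Proof of Claim]
For such a large $n$, let $k\ge0$ be the first time at which $|A^{-k}\gamma A^nw|\ge e^{-\chi}r_0$. This vector has length at most $r_0$, and $k\le n\chi(w)/\chi+O(1)$. By \eqref{eq: delta}, \eqref{eq: Lipschitz} and \eqref{eq: Phi},
\[
C^{-1}\le\delta(A^{-k}\gamma A^nx,\,A^{-k}\gamma A^nw)\le Ce^{tk}\delta(A^nx,A^nw)\le e^{tk-\tau(x)n+o(n)} .
\]
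Let $n\to\infty$.
\end{proof}

The subspace $\bigcap_{\gamma}\ker(P\gamma)$ is invariant and proper, so it is zero. Hence there is a finite set $\Omega\subset\Gamma$ with $\max_{\gamma\in\Omega}|P\gamma z|\ge c|z|$ for all $z\in V$.

Let $\tau^*$ be the essential supremum of $\tau$, and let $t>\tau^*$ be rational. By Lemma \ref{lem: Lipschitz} and Poincar\'e recurrence, almost every $A$-orbit visits $\bigcap_{\gamma\in\Omega}\gamma^{-1}Y(t,\ell)$ infinitely often, for some integer $\ell$. So the claim applies with some $\gamma\in\Omega$. Letting $t\to\tau^*$, we get $\tau^*\chi(w)\ge\tau(x)\chi$ for almost every $x$ and all nonzero $w\in\phi_x(F_x)$. Hence there is $\tau_0<\tau^*$ such that $\phi_x(F_x)\subset E$ almost everywhere on $\{\tau>\tau_0\}$.

For $w\in E$ we have $|PbA^nw|=|aA^nw|\ge c|A^nw|$. Apply the claim with $\gamma=b$, using recurrence to $b^{-1}Y(t,\ell)$ for rational $t>\tau(bx)$. This gives $\tau(bx)\ge\tau(x)$ almost everywhere on $\{\tau>\tau_0\}$. So for $\tau_0<t<\tau^*$, the set $\{\tau>t\}$ is invariant under $A$ and $b$ up to null sets, and hence under every $B_n$. It has positive measure, so by Theorem \ref{intro: density}(3) it has full measure. Both assertions follow.
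\end{proof}

The next lemma is the comparison of two stable leaves through a common forward image.

\begin{lemma}\label{lem: shape}
There are a nonzero vector space $F$ and a continuous injection $\phi:F\to E$ with the following property. For almost every $x$, there is a linear isomorphism $T_x:F_x\to F$ such that $\phi_x=\phi\circ T_x$.
\end{lemma}

\begin{proof}
Let $K$ be a block of measure greater than $1/2$ on which $\phi_x(F_x)\subset E$. After removing a null set, $K$ is the support of $m|_K$. Fix any $x,x'\in K$. By Theorem \ref{intro: density}(3), for large $n\in\mathcal N$ there are points
\[
x_n\in K,\quad x_n'=B_nx_n\in K,\quad\text{with}\quad x_n\to x,\quad x_n'\to x' .
\]
Since $A^nx_n'=bA^nx_n$, we can define linear maps
\[
T_n=(D_{g(x_n')}f^n)^{-1}\circ Q\circ D\rho(b)\circ D_{g(x_n)}f^n:F_{x_n}\to F_{x_n'} .
\]

\begin{claim*}
Suppose that, along a subsequence, $u_n\in F_{x_n}$ satisfy $u_n\to u$ and $T_nu_n\to u'$. Then $\phi_{x'}(u')=a\phi_x(u)$.
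\end{claim*}

\begin{proof}[Proof of Claim]
We have $|Df^nu_n|=O(e^{-(\tau-\eps)n})$. By Proposition \ref{prop: Phi}(2) and Taylor's formula for $\rho(b)$, we can write $\rho(b)f^n\Phi_{x_n}(u_n)=\Exp z_n$, where $z_n$ is based at $f^ng(x_n')$ and
\[
z_n=D\rho(b)Df^nu_n+O(e^{-3\tau n/2}).
\]
On $K$, the map $(Df^n)^{-1}Q$ has norm $O(e^{(\tau+2\eps)n})$. So $(Df^n)^{-1}Qz_n=T_nu_n+o(1)\to u'$. Proposition \ref{prop: Phi}(3) gives
\[
\rho(B_n)\Phi_{x_n}(u_n)\to\Phi_{x'}(u')=g(x'+\phi_{x'}(u')).
\]
On the other hand, by \eqref{eq: Bn},
\[
\rho(B_n)\Phi_{x_n}(u_n)=g\bigl(x_n'+B_n\phi_{x_n}(u_n)\bigr)\to g(x'+a\phi_x(u)).
\]
The claim follows by comparing the two limits.
\end{proof}

The maps $T_n$ are bounded. Otherwise we could choose $u_n\to0$ with $|T_nu_n|=1$ along a subsequence. The claim would then give a unit vector $u'$ with $\phi_{x'}(u')=0$, contradicting injectivity.

So a subsequence of $T_n$ converges to a linear map $T:F_x\to F_{x'}$, and $\phi_{x'}\circ T=a\circ\phi_x$. Since $a\circ\phi_x$ is injective, so is $T$. Exchanging $x$ and $x'$ shows that the dimensions agree, so $T$ is an isomorphism.

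Keeping $x'$ fixed, we conclude that all the maps $\phi_x$ with $x\in K$ agree with $\phi:=a^{-1}\circ\phi_{x'}$ up to a linear change of variable. Any two blocks of measure greater than $1/2$ intersect, and countably many of them cover almost all of $X$. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem: derivative}
There is a unit vector $v\in E$ such that, for almost every $x$, the curve $t\mapsto g(x+tv)$ has a nonzero derivative at $t=0$.
\end{lemma}

\begin{proof}
Fix $u_0\in F$ and put $s=\phi(u_0)$. Translation by $s$ preserves $m$. So there is $x$ such that Lemmas \ref{lem: fast} and \ref{lem: shape} hold at both $x$ and $x+s$. We have $g(x+s)=\Phi_x(T_x^{-1}u_0)$, and Proposition \ref{prop: Phi}(4) gives
\[
x+\phi(u_0+u)=(x+s)+\phi(T_{x+s}JT_x^{-1}u)\quad\text{for all }u\in F .
\]
Let $J_{u_0}\in GL(F)$ be the inverse of $T_{x+s}JT_x^{-1}$. Then
\[
\phi(u_0)+\phi(u)=\phi(u_0+J_{u_0}u)\quad\text{for all }u_0,u\in F .
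\]
Thus $E_0=\phi(F)$ is a subgroup of $E$. Pulled back by $\phi$, its group law is $u_0*u=u_0+J_{u_0}u$. This law is commutative and affine in $u$, so it is affine in each variable, and hence polynomial. So $(F,*)$ is a connected Lie group, and $\phi$ is a continuous injective homomorphism into $E$. Such a homomorphism is a smooth immersion. Therefore $E_0$ is a nonzero linear subspace, and $\phi:F\to E_0$ is a diffeomorphism.

Take a unit vector $v\in E_0$. Then $g(x+tv)=\Phi_x(T_x^{-1}\phi^{-1}(tv))$, and the conclusion follows from Proposition \ref{prop: Phi}(1).
\end{proof}

By irreducibility, we can fix a basis $v_1=v,v_2,\dots,v_d$ of $V$ inside $\Gamma v$. Regularity of $g$ along $v$ passes to each $v_i$ through the identity
\begin{equation}\label{eq: directions}
g(x+t\gamma v)=\rho(\gamma)\,g(\gamma^{-1}x+tv).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: L}]
By Lemma \ref{lem: derivative} and \eqref{eq: directions}, the derivatives $\partial_{v_i}g(x)$ exist almost everywhere. Define $L(x)$ by $L(x)v_i=\partial_{v_i}g(x)$.

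Let $w=\sum w_iv_i$ be small. There are numbers $t_i=w_i+O(|w|^2)$, independent of $x$, such that the points $x_0=x$, $x_i=x_{i-1}+t_iv_i$ end at $x_d=x+w$. Each map $x\mapsto x_{i-1}$ is a small translation. So, in measure,
\[
g(x_i)-g(x_{i-1})=t_iL(x_{i-1})v_i+o(|w|)=w_iL(x)v_i+o(|w|),
\]
where the second equality uses \eqref{eq: Lusin}. Summing gives \eqref{eq: in measure}. This property determines $L$ almost everywhere, so \eqref{eq: cocycle} follows from the chain rule.

It remains to show that $\mathcal K(x)=\ker L(x)$ is zero. By \eqref{eq: cocycle}, $\mathcal K(\gamma x)=\gamma\mathcal K(x)$. By Poincar\'e recurrence, $\mathcal K(x)$ is almost surely a recurrent point of $A$ on the space of subspaces of $V$. Every forward orbit of $A_+$ on this space converges to a fixed point of $A_+$, and $\Theta$ is an isometry preserving the set of these fixed points. So $\mathcal K(x)$ is fixed by $A_+$, and $\mathcal K(A^nx)=\Theta^n\mathcal K(x)$. It follows that for $s\in E$,
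\[
\operatorname{dist}\bigl(\mathcal K(x+s),\mathcal K(x)\bigr)=\operatorname{dist}\bigl(\mathcal K(A^nx+A^ns),\mathcal K(A^nx)\bigr).
\]
The right side tends to $0$ in measure, by \eqref{eq: Lusin}. So $\mathcal K$ is almost everywhere invariant under each translation along $v$. By equivariance, the same holds along each $v_i$. These translations generate the transitive group $\T^d$ or $G$. Hence $\mathcal K$ is almost everywhere equal to one $\Gamma$-invariant subspace. This subspace does not contain $v$, so it is zero.
\end{proof}

\subsection{Conjugacy bounds the Lyapunov exponents of all measures}

Theorem \ref{thm: L} says nothing about a given null set, such as a periodic orbit. In this subsection we obtain a bound that holds everywhere.

\begin{theorem}\label{thm: exponents}
For every ergodic invariant measure of $f$, all Lyapunov exponents are at least $-\chi$. Consequently, for every $\eps>0$ there is $C$ such that
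\begin{equation}\label{eq: uniform}
\Lip(f^{-n})\le Ce^{(\chi+\eps)n}\quad\text{for all }n\ge0 .
\end{equation}
\end{theorem}

We first compute the pointwise H\"older exponent of $g$ outside a countable set.

\begin{proposition}\label{prop: pointwise}
If $\Gamma x$ is infinite, then $\displaystyle\lim_{w\to0}\frac{\log\delta(x,w)}{\log|w|}=1$.
\end{proposition}

\begin{proof}
Let $Z$ be the closure in $M\times M\times S^{N-1}$ of the set of triples $\bigl(y,y',\frac{y'-y}{|y'-y|}\bigr)$ with $y\ne y'$. The part of $Z$ over the diagonal is the unit tangent bundle of $M$. The action $\rho$ induces a continuous action on $Z$. The additive cocycle
\[
\sigma(\gamma,z)=\log\frac{|\rho(\gamma)y'-\rho(\gamma)y|}{|y'-y|}
\]
extends continuously to $Z$, with value $\log|D\rho(\gamma)u|$ at a unit tangent vector $u$. Put $\bar\sigma(z)=\int\sigma(\gamma,z)\,d\nu(\gamma)$.

Take nonzero vectors $w_k\to0$, and let $n_k=\lfloor\lambda^{-1}\log(1/|w_k|)\rfloor$. Let $z_k\in Z$ be the point over $(g(x),g(x+w_k))$. Let $\eta_k$ be the average of the laws of $\gamma_jz_k$ for $0\le j<n_k$. Writing $\delta_j=\delta(\gamma_jx,\gamma_jw_k)$, we have
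\begin{equation}\label{eq: telescope}
\int\bar\sigma\,d\eta_k=\frac{\mathbb E\log\delta_{n_k}-\log\delta(x,w_k)}{n_k}.
\end{equation}
Fix $\eps\in(0,1)$. By Theorem \ref{thm: walk}(3), the following event has probability tending to $1$ as $k\to\infty$:
\begin{equation}\label{eq: event}
\begin{aligned}
|\gamma_jw_k|&\le e^{-\eps\lambda n_k/2}&&\text{for all }j\le(1-\eps)n_k,\\
|\gamma_jw_k|&>r_0&&\text{for some }j\le(1+\eps)n_k .
\end{aligned}
\end{equation}

\begin{claim*}
$\mathbb E\log\delta_{n_k}=o(n_k)$.
\end{claim*}

\begin{proof}[Proof of Claim]
On the event \eqref{eq: event}, let $j_*+1$ be the first time at which $|\gamma_jw_k|>r_0$. Then $|j_*-n_k|\le\eps n_k+1$, and $|\log\delta_{j_*}|\le C$ by \eqref{eq: delta}. The increments of $\log\delta_j$ are uniformly bounded. So on this event $|\log\delta_{n_k}|\le C\eps n_k+C$ and $|\log\delta_0|\le Cn_k$, with $C$ independent of $\eps$. Since $\delta_0$ is not random, the second bound shows that $|\log\delta_{n_k}|\le Cn_k$ off the event as well. The claim follows because $\eps$ is arbitrary.
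\end{proof}

\begin{claim*}
$\int\bar\sigma\,d\eta_k\to\lambda$.
\end{claim*}

\begin{proof}[Proof of Claim]
Let $\eta$ be a weak limit point of $(\eta_k)$. It is $\nu$-stationary. By \eqref{eq: event} and \eqref{eq: delta}, it is carried by the unit tangent bundle. By Theorem \ref{thm: walk}(1), it projects to $g_*m$.

Let $u\in T_{g(x')}M$ be a random unit vector with law $\eta$, independent of the walk. By \eqref{eq: cocycle}, almost surely
\[
D\rho(\gamma_n)u=L(\gamma_nx')\,\gamma_n\,L(x')^{-1}u .
\]
Both $x'$ and $\gamma_nx'$ have law $m$. So the norms of $L^{\pm1}$ at these points are bounded in probability, uniformly in $n$. By Theorem \ref{thm: walk}(3), $\frac1n\log|D\rho(\gamma_n)u|\to\lambda$ in probability. These random variables are uniformly bounded, and by stationarity each has mean $\int\bar\sigma\,d\eta$. So this integral equals $\lambda$.
\end{proof}

The two claims and \eqref{eq: telescope} give $\log\delta(x,w_k)=-\lambda n_k+o(n_k)$, as required.
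\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: exponents}]
Suppose that an ergodic measure $\eta$ of $f$ has smallest exponent $-\tau<-\chi$. Take $t\in(\chi,\tau)$ such that all the other exponents of $\eta$ are greater than $-t$.

\begin{claim*}
There are $y\in M$ with infinite $\Gamma$-orbit, $c>0$, and points $y_n\in M$ for infinitely many $n$, such that
\[
|y_n-y|=O(e^{-tn}),\qquad\max_{0\le j\le n}|f^{-j}y_n-f^{-j}y|\ge c .
\]
\end{claim*}

\begin{proof}[Proof of Claim]
First suppose that $\eta$ has no atoms. Take a block $K\subset M$ with $\eta(K)>0$ and $\eps<\tau-t$. By Remark \ref{rmk: countable} and recurrence, there is $y$ with infinite $\Gamma$-orbit such that $f^{-n}y\in K$ for infinitely many $n>0$. For these $n$, put $y_n=f^n\Phi_{f^{-n}y}(u_n)$, where $u_n\in F_{f^{-n}y}$ is a unit vector. The first estimate follows from Proposition \ref{prop: Phi}(2). The second holds at $j=n$, since $\Phi$ is continuous on $K$ and each $\Phi_{y'}$ is injective.

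Otherwise $\eta$ is carried by the orbit of a point $q$ of some period $k$. Work in a chart centered at $q$. Split vectors as $z=z'+z''$, where $z'$ is the spectral component for the eigenvalues of $D_qf^{-k}$ of modulus $e^{k\tau}$. Choose a norm $\max(|z'|,|z''|)$ in which $D_qf^{-k}$ multiplies $|z'|$ by more than $e^{kt}$, and $|z''|$ by less than $e^{kt}$. There is then a small ball $B$ about $q$ with the following property. If two points of $B$ have their difference in the cone $|z''|\le|z'|$, then so do their images under $f^{-k}$, and the difference grows by a factor of at least $e^{kt}$.

For all small $s\in E^+$, the point $y=g(h(q)+s)$ satisfies $f^{-kj}y\in\frac12B$ for every $j\ge0$. By Remark \ref{rmk: countable}, we can choose $s$ so that $y$ has infinite $\Gamma$-orbit. Take a vector $z$ in the cone that is longer than the diameter of $B$. For large multiples $n$ of $k$, put $y_n=y+e^{-tn}z$ in the chart. By the cone property, $f^{-kj}y_n\notin B$ for some $j\le n/k$. This gives the second estimate.
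\end{proof}

Write $y=g(x)$ and $y_n=g(x+w_n)$, with $w_n\to0$. Proposition \ref{prop: pointwise} gives $|w_n|\le e^{-tn+o(n)}$. Hence
\[
\max_{0\le j\le n}|A^{-j}w_n|\le e^{\chi n}|w_n|\to0 .
\]
By \eqref{eq: delta}, this contradicts the claim. So the first assertion holds.

By \cite{Sc}, the uniform growth rate of a continuous subadditive sequence over a compact system is the supremum of its growth rates for ergodic measures. Applying this to $\log\|Df^{-n}\|$ gives \eqref{eq: uniform}.
\end{proof}

\subsection{Bootstrap of the regularity}

We now improve the regularity of $g$ in three steps: H\"older, $C^1$, and smooth.

\begin{proposition}\label{prop: Holder}
The map $g$ is $\theta$-H\"older continuous for every $\theta\in(0,1)$.
\end{proposition}

\begin{proof}
Define $\eps>0$ by $\theta=1-\eps-(1+\chi)\eps/\chi^+$. The sets
\[
\{x\in X:\ \delta(x,w)\le j|w|^{1-\eps}\text{ for all }|w|\le r_0\},\qquad j\ge1,
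\]
are closed. By Proposition \ref{prop: pointwise} and Remark \ref{rmk: countable}, they cover all but countably many points. By Baire's theorem, one of them has interior.

Let $\Sigma$ be the set of points that have no neighborhood on which $g$ is $(1-\eps)$-H\"older. It is closed and $\Gamma$-invariant, and we have just seen that it is proper. So it is finite, by Theorem \ref{thm: walk}(2).

For $p\in\Sigma$ put $g_p(z)=g(p+z)$. We must show that $g_p$ is $\theta$-H\"older near $0$. Fix a small $r_1>0$ such that all the maps $g_p$, $p\in\Sigma$, are $(1-\eps)$-H\"older on the shell $r_1/2\le|z|\le2\|A\|r_1$.

\begin{claim*}
Fix $\gamma\in\Gamma$ and $c>0$. If $z\ne0$ is small enough, $|P^+\gamma z|\ge c|z|$ and $|t|\le|z|$, then
\[
|g_p(z+t\gamma^{-1}v)-g_p(z)|\le C|t|^\theta .
\]
\end{claim*}

\begin{proof}[Proof of Claim]
Let $n$ be the first time at which $|A^n\gamma z|\ge r_1$. Then $e^{\chi^+n}\le C/|z|$. Both $A^n\gamma z$ and $A^n\gamma z+tA^nv$ lie in the shell. With $p'=A^n\gamma p\in\Sigma$, we have $g_p=\rho(\gamma)^{-1}\circ f^{-n}\circ g_{p'}\circ A^n\gamma$. By \eqref{eq: uniform}, the difference in the claim is at most
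\[
Ce^{(\chi+\eps)n}\bigl(e^{-\chi n}|t|\bigr)^{1-\eps}=C|t|^{1-\eps}e^{(1+\chi)\eps n}\le C|t|^{1-\eps}|z|^{-(1+\chi)\eps/\chi^+}\le C|t|^\theta .\qedhere
\]
\end{proof}

Let $z_0\in V$ be a unit vector. For any nonzero linear form $\xi$ on $V$, the conditions $P^+\gamma z_0\ne0$ and $\xi(\gamma^{-1}v)\ne0$ are Zariski open, and each is nonempty by irreducibility. So some $\gamma\in\Gamma$ satisfies both. Hence $V$ has a basis of vectors $\gamma^{-1}v$ with $P^+\gamma z_0\ne0$.

Suppose that $z$ is small, that $z/|z|$ is close to $z_0$, and that $|z'-z|/|z|$ is small. Join $z$ to $z'$ by $d$ segments parallel to these basis vectors. The segments have length $O(|z'-z|)$, and the claim applies to each of them. By compactness of the unit sphere, there is $c_1\in(0,1)$ such that, for all small $z$,
\[
|g_p(z')-g_p(z)|\le C|z'-z|^\theta\quad\text{whenever }|z'-z|\le c_1|z| .
\]
Summing over the points $(1-c_1)^jz$ gives $|g_p(z)-g_p(0)|\le C|z|^\theta$. This handles the remaining case $|z'-z|>c_1|z|$, in which $|z|+|z'|\le C|z'-z|$.
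\end{proof}

\begin{proposition}\label{prop: C1}
The map $g$ is a $C^1$ diffeomorphism. After changing $L$ on a null set, we have $L=Dg$, and
\begin{equation}\label{eq: three halves}
|g(x+s)-g(x)-L(x)s|\le C|s|^{3/2}\quad\text{for all }x\in X,\ s\in E,\ |s|\le1 .
\end{equation}
\end{proposition}

\begin{proof}
For such $x$ and $s$, put
\[
\zeta_n=\Pi_{g(A^nx)}\bigl(g(A^nx+A^ns)-g(A^nx)\bigr),\qquad u_n(x,s)=(D_{g(x)}f^n)^{-1}\zeta_n .
\]
Use \eqref{eq: Taylor}, Proposition \ref{prop: Holder} with $\theta=3/4$, and \eqref{eq: uniform} with $\eps=\chi/4$. They give
\[
|u_{n+1}-u_n|\le Ce^{5\chi n/4}\bigl(e^{-\chi n}|s|\bigr)^{3/2}=Ce^{-\chi n/4}|s|^{3/2}.
\]
So $u_n$ converges uniformly to a continuous function $u_\infty$, and \eqref{eq: three halves} holds with $u_\infty(x,s)$ in place of $L(x)s$.

Fix $s$. By \eqref{eq: cocycle}, for almost every $x$,
\[
u_n(x,s)-L(x)s=L(x)A^{-n}L(A^nx)^{-1}\bigl(\zeta_n-L(A^nx)A^ns\bigr).
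\]
Here $\|A^{-n}\|=e^{\chi n}$, and $L(A^nx)^{-1}$ is bounded in measure. By \eqref{eq: in measure}, the last factor is $o(e^{-\chi n})$ in measure. Hence $u_\infty(x,s)=L(x)s$ almost everywhere. By continuity, $u_\infty(x,s)$ is linear in $s$ for every $x$.

So $\partial_vg$ exists everywhere and is continuous. By \eqref{eq: directions}, the same holds for every $\partial_{v_i}g$. Thus $g$ is $C^1$. We may take $L=Dg$, and then \eqref{eq: cocycle} and \eqref{eq: three halves} hold everywhere.

The set $\Sigma'$ where $L$ is not invertible is closed, invariant and null. So it is finite. For $p\in\Sigma'$, the kernel of $L(p)$ is nonzero and invariant under the stabilizer of $p$, which has finite index in $\Gamma$. Hence $L=0$ on $\Sigma'$. For $p\in\Sigma'$ and small nonzero $s\in E$, estimate \eqref{eq: three halves} now gives
\[
\delta(p,s)\le\Lip(f^{-n})\,\delta(A^np,A^ns)\le Ce^{5\chi n/4}e^{-3\chi n/2}\to0 .
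\]
This contradicts the injectivity of $g$. So $\Sigma'$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro: main}]
It suffices to treat finite $r$. By Proposition \ref{prop: C1} and \eqref{eq: cocycle}, we now have $\|Df^{-n}\|\le Ce^{\chi n}$. Fix $x\in X$ and $n\ge1$. For $|t|\le1$ and $0\le j\le n$, define curves
\[
c_n(t)=\Exp_{g(A^nx)}\bigl(tL(A^nx)A^nv\bigr),\qquad c_j=f^{j-n}\circ c_n .
\]
By \eqref{eq: three halves}, $|c_n(t)-f^ng(x+tv)|\le Ce^{-3\chi n/2}$. Hence
\begin{equation}\label{eq: approximation}
|c_0(t)-g(x+tv)|\le Ce^{-\chi n/2}.
\end{equation}
Let $c_j^{(k)}=\nabla_t^{k-1}\dot c_j$ denote the covariant derivatives.

\begin{claim*}
For $1\le k\le r$ we have $|c_j^{(k)}|\le Ce^{-k\chi j}$, with $C$ independent of $x$, $t$, $j$ and $n$.
\end{claim*}

\begin{proof}[Proof of Claim]
For $k=1$, this follows from $|\dot c_n|\le Ce^{-\chi n}$. Let $k\ge2$, and assume the claim for lower orders. By the chain rule, $c_{i-1}^{(k)}-Df^{-1}c_i^{(k)}$ is a sum of bounded multilinear expressions in $c_i^{(k_1)},\dots,c_i^{(k_l)}$, where $l\ge2$ and $k_1+\dots+k_l=k$. So it is $O(e^{-k\chi i})$. Since $c_n$ is a geodesic, $c_n^{(k)}=0$. Therefore
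\[
|c_j^{(k)}|\le C\sum_{i>j}e^{\chi(i-j)}e^{-k\chi i}\le Ce^{-k\chi j}.\qedhere
\]
\end{proof}

By the claim and \eqref{eq: approximation}, the curves $t\mapsto g(x+tv)$ are uniform limits of curves with uniformly bounded $C^r$ norms. So the $r$-th finite differences of $g$ along $v$, with step $t$, are $O(|t|^r)$. Hence the distributional derivative $\partial_v^rg$ lies in $L^\infty$. By \eqref{eq: directions}, so does each $\partial_{v_i}^rg$.

The operator $\sum_i\partial_{v_i}^{2r}$ on $X$ is elliptic of order $2r$, and it sends $g$ into $W^{-r,p}$ for every $1<p<\infty$. By elliptic regularity, $g\in W^{r,p}$ for all such $p$. By the Sobolev embedding theorem, $g\in C^{r-1+\alpha}$ for every $\alpha\in(0,1)$. Since $g$ is a $C^1$ diffeomorphism, its inverse $h$ has the same regularity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro: equivalence}]
Clearly item 2 implies item 1. Conversely, let $h$ be a homeomorphism such that all the maps $hf_ih^{-1}$ are affine, and let $\Gamma$ be the group they generate. Their linear parts are conjugate to those of the $f_i$ by the map that $h$ induces on homology. So the action of $\Gamma$ is standard. Theorem \ref{intro: main}, applied to $\rho(\gamma)=h^{-1}\gamma h$, shows that $h$ is a $C^\infty$ diffeomorphism. The remaining assertions hold for affine maps and are preserved by smooth conjugacy.
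\end{proof}

\end{document}
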